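# Nearby cycles and the rationality of Beilinson's height pairing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Beilinson's $\ell$-adic height pairing on homologically trivial cycles over a function field of characteristic $p$ is rational and independent of $\ell$. Over a base of any dimension the pairing lifts to the Picard group, as conjectured by Rössler and Szamuely. Over $p$-adic fields we deduce the rationality of local heights from the weight-monodromy conjecture alone. The proof treats all primes at once. It uses the monoidal structure of nearby cycles to control discriminants, and then applies global reciprocity.

## Introduction

Intersection numbers of algebraic cycles can be computed in $\ell$-adic cohomology, yet they are rational and do not depend on $\ell$. Through the Lefschetz–Verdier formula, this gives independence of $\ell$ for traces of correspondences. For homologically trivial cycles the intersection numbers vanish, and the height pairing of Beilinson [Be] and Bloch [Bl] takes their place. Over the function field of a curve, Beilinson defined this pairing unconditionally, with values in $\mathbb Q_\ell$. Rössler and Szamuely [RS] extended it to bases of any dimension. The definition corrects a cycle by a cohomology class supported on the bad fibers. This class is not known to be algebraic, so the rationality of the pairing is not clear. Our main result is the following.

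**Theorem 0.1.** *Let $B$ be a smooth integral variety over an algebraically closed field $k$ of characteristic $p>0$. Let $X$ be smooth and projective of pure dimension $d$ over $k(B)$, and let $a+b=d+1$. For $\ell\ne p$, let $\mathrm{CH}^*_\ell(X)$ be the group of cycle classes with trivial geometric $\ell$-adic cohomology class. There is a pairing*
$$h_\ell\colon \mathrm{CH}^a_\ell(X)\times \mathrm{CH}^b_\ell(X)\to \mathrm{Pic}(B)\otimes\mathbb Q$$
*whose composite with the cycle class map to $H^2(B,\mathbb Q_\ell(1))$ is the pairing of Beilinson and Rössler–Szamuely. The pairings $h_\ell$ and $h_{\ell'}$ agree wherever both are defined. In particular, if $B$ is a projective curve, Beilinson's height is a rational number independent of $\ell$.*

This proves [RS, Conjecture 1.3] in positive characteristic. It also gives a Mordell–Weil theorem modulo the kernel of the pairing (Corollary 4.3).

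The theorem comes from a local statement, conjectured in [Be, §2.2]. Let $K$ be a complete discretely valued field whose residue field is finitely generated over $\mathbb F_p$. Consider the following condition on a smooth projective $K$-variety $X$.

**(WM)** Some alteration of $X$ has a polarized strictly semistable model over a finite extension of $K$. Moreover, this alteration and its smooth iterated hypersurface sections satisfy the weight-monodromy conjecture for all $\ell\neq p$.

By [dJ], [D1] and [It], condition (WM) always holds if $K$ has characteristic $p$.

**Theorem 0.2.** *Assume (WM). Let $z$ and $w$ be disjoint cycles on $X$ whose codimensions add up to $\dim X+1$. For every $\ell\ne p$ for which $z$ and $w$ are geometrically homologically trivial, Beilinson's local height $\langle z,w\rangle_\ell\in\mathbb Q_\ell$ is defined. It is a rational number, the same for all such $\ell$.*

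**Remark 0.3.** Over complex function fields, rationality follows from Betti cohomology. In characteristic $p$, the lifting to $\mathrm{Pic}(B)$ was known for good reduction [RS], and Kahn [Kah] constructed such a pairing on a subgroup that conjecturally contains $\mathrm{CH}^*_\ell(X)$ up to torsion. Algebraic corrections on the bad fibers were constructed for abelian varieties by Künnemann [Kü], and under standard conjectures in [BGS] and [Zh]. We assume no standard conjecture.

In mixed characteristic our result is conditional. It shows that the weight-monodromy conjecture suffices to define the real-valued height pairing over number fields. By Scholze [Sc], (WM) holds for complete intersections of dimension at least $3$ with projective strictly semistable reduction. We do not prove that the pairing is nondegenerate, or that homological triviality is independent of $\ell$.

The proof has two parts. Local heights can be written in terms of algebraic cycles and inverses of Lefschetz operators, that is, by means of André's motivated cycles [An1], [An2]. Hodge theory would give such an expression by positivity, as in [GN]. We obtain it by induction on hypersurface sections instead.

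We also need to know that the resulting numbers are rational. Taken at all primes together, they form a ring $E$ of finite adeles. We realize elements close to $1$ as ratios of discriminants of Lefschetz forms, and show that such a ratio is a rational multiple of a square *in $E$*. The extraction of square roots can then be repeated, and the reciprocity law for the cyclotomic $\mathbb Z_2$-extension gives $E=\mathbb Q$.

Discriminants are controlled by a degeneration. Here we follow the principle used by Lu and Zheng [LZ, §3]: nearby cycles are symmetric monoidal, so they carry duals, pairings and traces to the special fiber. We need the motivic version, which is due to Ayoub.

Several related ideas should be mentioned. Pál [Pá] computes the discriminant of the middle cohomology in each $\mathbb Q_\ell^\times/\mathbb Q_\ell^{\times2}$; for us it is essential that the square root lie in $E$. Ancona [Anc] used a product formula to study the standard conjectures. The role of integrality at almost all primes is similar to its role in Stix's work on birational sections [St]. Our monodromy computation uses the moment method of Larsen and Katz [Ka].

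Section 1 sets up adelic motivated classes. Section 2 treats discriminants, and Section 3 contains the reciprocity argument. The theorems on heights are proved in Section 4.

## 1. Adelic motivated classes

We define a tensor category in Subsection 1.1. Subsections 1.2 and 1.3 contain the linear algebra that we need in it.

In Sections 1–3, $k=\overline{\mathbb F}_p$. Varieties are smooth, projective and equidimensional unless we say otherwise. A polarization is an ample $\mathbb Q$-divisor class. Tate twists are often omitted from the notation.

### 1.1. The category

Let $\mathbb A$ be the ring of finite adeles of $\mathbb Q$. Let $\mathbb A'$ be obtained from it by replacing $\mathbb Q_p$ with $W(k)[1/p]$. Let $H^*(X)$ be the restricted product of the rational $\ell$-adic cohomologies of $X$, with crystalline cohomology at $p$. We use the following facts.

- Hard Lefschetz holds at every prime. The characteristic polynomial of Frobenius in each degree is rational and independent of the prime. Hence the Künneth projectors are algebraic, simultaneously at all primes [D1], [KM].
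- For almost all $\ell$, cohomology with $\mathbb Z_\ell$-coefficients is torsion-free and satisfies hard Lefschetz [Ga, Théorème and Complément 6].

Thus $H^*(X)$ is a graded free $\mathbb A'$-module. If $\dim X=n$ and $L$ is a polarization, then $L^i\colon H^{n-i}(X)\to H^{n+i}(X)$ is an isomorphism. Its top exterior power is an algebraic class on $X^{2b_{n-i}}$. A *Lefschetz determinant* is an external product of such classes.

**Definition 1.1.** A class $\alpha\in H^{2a}(X)$ is *motivated* if $\alpha\boxtimes\sigma$ is the class of a $\mathbb Q$-cycle for some Lefschetz determinant $\sigma$. We let $E$ be the ring of motivated classes on a point.

We have $E\subseteq\mathbb A$, since algebraic classes are fixed by the normalized crystalline Frobenius. Motivated classes are stable under sums, products, pullback and pushforward. Cramer's rule shows that $(L^i)^{-1}$ is motivated. Hence so are the Lefschetz projectors.

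Let $\mathcal A$ be the idempotent-complete rigid tensor category of motives defined with motivated correspondences. It is graded by weight, $\mathrm{End}(\mathbf 1)=E$, and $H^*$ is faithful on it. We regard each $H^i(X)$ as an object of $\mathcal A$. For a smooth ample divisor $F\subset X$, restriction is an isomorphism in $\mathcal A$ in degrees $<n-1$, and there is an orthogonal decomposition
$$H^{n-1}(F)=H^{n-1}(X)\perp \mathrm{Van}(F). \tag{1.1}$$

**Lemma 1.2.** *For every maximal ideal $\mathfrak m$ of $E$ there is a tensor functor $\omega_{\mathfrak m}$ from $\mathcal A$ to finite-dimensional graded vector spaces over an extension of $E/\mathfrak m$, such that the following hold.*

(a) *A morphism that becomes surjective under every $\omega_{\mathfrak m}$ has a section.*

(b) *A bounded complex whose cohomology under every $\omega_{\mathfrak m}$ lies in one fixed degree is homotopy equivalent to an object of $\mathcal A$ placed in that degree.*

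*Proof.* Objects of even weight are killed by an exterior power, and objects of odd weight by a symmetric power. By [AK, Théorème 9.2.2] and [D2, Théorème 7.1], the idempotent completion of $\mathcal A/\mathfrak m\mathcal A$ modulo numerically trivial morphisms is semisimple. It is Tannakian after the usual change of signs. Let $\omega_{\mathfrak m}$ be a fiber functor.

Let $f\colon M\to N$ be as in (a). For each $\mathfrak m$, semisimplicity gives $g$ with $\omega_{\mathfrak m}(fg)=\mathrm{id}$. By Cayley–Hamilton, $e\cdot\mathrm{id}_N$ factors through $f$ for some $e\notin\mathfrak m$. These elements $e$ generate the unit ideal, which proves (a). For (b), apply (a) and its dual at the two ends of the complex. ∎

The cohomology theory $\omega_{\mathfrak m}H^*$ satisfies both Lefschetz theorems. It has the usual Betti numbers, because these are traces.

### 1.2. Norms

A polarization $L$ makes $H^*(X)$ a representation of $\mathfrak{sl}_2$. Write $\alpha_{(s)}$ for the component of $\alpha$ of type $\mathrm{Sym}^s$. Let $\alpha=\sum_r L^r\alpha_r\in H^{2a}(X)$, with $\alpha_r$ primitive, and put $s_r=n-2a+2r$. Define
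$$\|\alpha\|^2=\sum_r(-1)^{a-r}\frac{r!}{(s_r-r)!}\int_X\alpha_r^2L^{s_r}.$$
This is only a notation for an element of $\mathbb A'$; no positivity is asserted.

We have $\|\alpha\|^2=\sum_s\|\alpha_{(s)}\|^2$. We also have $\|\alpha\|^2=(-1)^a\int\alpha\cdot\mathsf w\alpha$, where $\mathsf w$ is the Weyl element of $\mathrm{SL}_2$. It follows that $\|\alpha\boxtimes\alpha'\|^2=\|\alpha\|^2\|\alpha'\|^2$.

Let $\Sigma\subseteq E$ be the set of sums of squares.

**Lemma 1.3.** *Given finitely many elements of $\Sigma$, there is a connected polarized variety $X$ of odd dimension $n$ with the following property. Each of the given elements is a positive rational combination of numbers $\|\beta_{(s)}\|^2$, where $s\geq3$ is odd and $\beta\in H^{n+s}(X)$ is algebraic.*

*Proof.* The operator $\mathsf wL^i$ acts on each Lefschetz component of $H^{n-i}$ by a nonzero rational scalar. Hence $\|\sigma\|^2\in\mathbb Q^\times$ for every Lefschetz determinant $\sigma$. Replacing $\sigma$ by $\sigma\boxtimes\sigma$ makes this number positive. For $x\in E$ and suitable $\sigma$, the class $\alpha=x\sigma$ is algebraic and $x^2=\|\alpha\|^2/\|\sigma\|^2$.

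Treat connected components separately, and pull the finitely many classes $\alpha$ back to the product of their varieties with a large projective space. This multiplies norms by positive rational numbers. We can arrange that $n$ is odd and $\deg\alpha\le n-3$, so that only components with $s\ge3$ occur. Finally, $\|\alpha_{(s)}\|^2$ is a positive rational multiple of $\|\beta_{(s)}\|^2$, where $\beta=L^j\alpha$ has degree $n+s$. ∎

### 1.3. Orientations

A *quadratic object* is an object $M$ of $\mathcal A$, of weight zero and constant rank, with a symmetric isomorphism $M\simeq M^\vee$. We write $M\langle c\rangle$ for $M$ with its form multiplied by $c\in\mathbb Q^\times$.

**Definition 1.4.** A quadratic object $M$ is *oriented* if there is an isomorphism $\mathbf 1\simeq\det M$ in $\mathcal A$ under which the form becomes a rational number.

**Remark 1.5.**

(a) If two of $M$, $M'$ and $M\perp M'$ are oriented, so is the third. Scaling preserves oriented objects. Hyperbolic objects and objects of the form $M\perp M\langle c\rangle$ are oriented.

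(b) If $M$ is oriented for two forms, the ratio of their determinants lies in $\mathbb Q^\times E^{\times2}$.

(c) Suppose that $M$ has an isometry $\varphi$ in $\mathcal A$ with $\det(1-\varphi^2)\in\mathbb Q^\times$. Then $M$ is oriented. Indeed, the rank is even and $\det\varphi=1$. The Pfaffian of the alternating form $(x,(\varphi-\varphi^{-1})y)$ is then a morphism $\det M\to\mathbf 1$ with square $\det(1-\varphi^2)$.

## 2. Discriminants

This section proves the following theorem.

**Theorem 2.1.**

(a) *If $Y$ has even dimension $d$, then $H^d(Y)$ is oriented.*

(b) *If $X$ has odd dimension $n$ and $L$ is a polarization, then $H^{n-1}(X)$ is oriented for the form $\int xyL$.*

In Subsection 2.1 we use Frobenius to orient the variable cohomology of one member of a family. In Subsection 2.2 we transport the orientation to a degenerate member. We conclude in Subsection 2.3.

### 2.1. Orientations from Frobenius

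Let $A$ be a sufficiently high power of an ample line bundle. We consider two families of varieties $F$, each with a quadratic object $M(F)$.

(I) $X$ is connected of odd dimension $n\ge3$, the divisor $F\in|A|$ is smooth, and $M(F)=\mathrm{Van}(F)$.

(II) $Y$ is connected of even dimension $d\ge2$, and $F$ is a smooth double cover $y^2+fy+g=0$, with $f\in H^0(A)$ nonzero and $g\in H^0(A^2)$. Here $M(F)$ is the part of $H^*(F)$ on which the involution $y\mapsto -f-y$ acts by $-1$.

In (II), the complement of the ramification divisor is affine. By Artin vanishing and duality, $M(F)$ lies in degree $d$.

**Lemma 2.2.** *In either family, if $M(F)$ has even rank, then it is oriented for some $F$.*

*Proof.* Fix $\ell\ne p$ and descend to $\mathbb F_q$. The rank $r$ of $M(F)$ tends to infinity with $A$. We may therefore assume that $r\ge5$ and that $A$ separates any ten points. Choose the equation of $F$ uniformly at random over $\mathbb F_q$, and let $q\to\infty$.

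In (I), the normalized trace of Frobenius on $M(F)$ is
$$q^{-(n-1)/2}\sum_{x\in X(\mathbb F_q)}\bigl(1_{x\in F}-q^{-1}\bigr)+O(q^{-1/2}).$$
In (II) it is $q^{-d/2}\sum_{x\in Y(\mathbb F_q)}(n_x-1)$, where $n_x$ is the number of rational points above $x$. The variable $n_x-1$ is bounded, with mean $0$ and variance $1-q^{-1}$.

In both sums any ten terms are independent. The moments of order at most ten therefore tend to those of the standard Gaussian. The excluded equations have density $O(q^{-1})$, so by Hölder's inequality they do not affect the limit of the eighth moment.

By the trace formula and [D1], the geometric monodromy group $G\subseteq \mathrm O(r)$ is reductive and has exactly $105$ independent invariants in the eighth tensor power. This is also the number for $\mathrm O(r)$. For $r\ge5$, such a group contains $\mathrm{SO}(r)$ [GT, Theorem 1.4].

Since $r$ is even, Chebotarev's theorem gives a member whose normalized Frobenius has no eigenvalue $\pm1$ on $M(F)$. Its characteristic polynomial is rational and the same at all primes. Remark 1.5(c) applies. ∎

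### 2.2. Transport by nearby cycles

Let $\mathrm{DM}(-)$ denote constructible motives with rational coefficients. For any separated $k$-scheme $W$ of finite type, let $h(W)$ and $h_c(W)$ be its cohomological motives with ordinary and compact supports. The weight complex [Bo], [Ao] gives an exact symmetric monoidal functor
$$T\colon \mathrm{DM}(k)\to K^b(\mathcal A).$$
If $W$ is smooth, then $Th(W)$ is represented by a complex in degrees $\le0$.

Let $R=R_{\mathfrak m}$ be the cohomology of $\omega_{\mathfrak m}T$. We grade it by the sum of the weight and the degree in the complex. The Euler characteristic of $R(M)$ is the categorical dimension of $M$, so it can be computed $\ell$-adically. If $M$ is a Chow motive, the same holds for each Betti number, since the Künneth projectors are algebraic.

Let $U=\mathbb P^1-S$, with $S$ finite and nonempty. Write $\Gamma$ and $\Gamma_c$ for the direct images from $U$ to the point. For $s\in S$, let $\partial_s$ be the stalk at $s$ of the direct image to $\mathbb P^1$. Let $\Upsilon_s$ and $\Psi_s$ be the unipotent and total nearby cycle functors. We use the following results of Ayoub ([Ay1, §§3.3, 3.6], [Ay2, §§10, 11]; see also [Pr]).

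- All these functors commute with $\ell$-adic realization. There are triangles $\Gamma_c\to\Gamma\to\bigoplus_s\partial_s$ and $\partial_s\to\Upsilon_s\to\Upsilon_s(-1)$. The functor $\Upsilon_s$ is a direct summand of $\Psi_s$.
- The functor $\Psi_s$ is symmetric monoidal, and $\Gamma\to\Psi_s$ respects products.
- Nearby cycles commute with proper direct image and smooth pullback. For a strictly semistable family, the restriction of $\Psi\mathbf 1$ to a component is the direct image of $\mathbf 1$ from the complement of the other components.

**Construction 2.3.** Take $Y$ and $A$ as in (II). Let $\mathbf P$ be the projective completion of the line bundle $A$. It has a tautological bundle $\xi$ and coordinates $y\in H^0(\xi)$, $w\in H^0(\xi\otimes A^{-1})$. Consider the linear system
$$ay^2+fyw+gw^2=0,\qquad a\in k.$$
Fix a member $F_\infty$ of (II), and let $\pi\colon\mathcal F\to\mathbb P^1$ be a general pencil through it.

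The system generates $2$-jets away from $w=0$. A dimension count then shows that the singular fibers with $a\ne0$ have only ordinary quadratic singularities.

Exactly one fiber has $a=0$; call it $F_0$. It is the union of $Y=\{w=0\}$ and $Y'=\{fy+gw=0\}$. The variety $Y'$ is the blow-up of $Y$ along the smooth subvariety $Z=\{f=g=0\}$. The two components meet along $D=\{f=0\}$, whose normal bundles in $Y$ and $Y'$ are $A$ and $A^{-1}$. Near $D$ the pencil has the form $t=w(f+gw)\cdot(\text{unit})$, so it is strictly semistable at $0$.

Let $S$ contain $0$, $\infty$ and the singular values. Let $V\in\mathrm{DM}(U)$ be the anti-invariant part of $\pi_*\mathbf 1(d/2)[d]$. It carries a perfect symmetric pairing. Its $\ell$-adic realization is a local system in degree zero, whose rank we denote by $r$.

**Lemma 2.4.** *For every $s\in S$ and every $\mathfrak m$, the space $R(\Psi_sV)$ lies in degree zero.*

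*Proof.* Suppose first that $s\neq0$. It suffices to show that $\Psi_s\pi_*\mathbf 1$ is a Chow motive.

Blowing up the singular points of $F_s$ produces smooth quadrics of odd dimension. Their motives are generated by powers of the hyperplane class, and this class extends to the blow-up. So $h(F_s)$ is a summand of the motive of the blow-up.

The cone of $h(F_s)\to\Psi_s\pi_*\mathbf 1$ is a sum of contributions of the singular points. By [SGA7, XV 1.3.2], each contribution can be computed in a family of smooth quadrics degenerating to a cone. There it equals $\mathbf 1(-d/2)[-d]$. An extension of Chow motives is a Chow motive, which proves the claim.

For $s=0$ we have a triangle
$$h_c(Y'-D)\to\Psi_0\pi_*\mathbf 1\to h(Y-D). \tag{2.1}$$
Let $i>d$. The Lefschetz theorems for $R$ give $R^ih(Y-D)=0$. They also show that restriction from $Y'$ to $D$ is surjective in degrees $\geq d$. Hence
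$$\dim R^ih_c(Y'-D)=b_i(Y)+b_{i-2}(Z)-b_i(D)=b_i(Y).$$
The invariant summand $h(Y)$ accounts for all of this. So $R(\Psi_0V)$ vanishes in positive degrees, and by self-duality also in negative degrees. ∎

Let $\varepsilon$ be the rank one Artin motive on $U$ attached to the quadratic character $\det V_\ell$, for one fixed $\ell\ne p$. Put $\mathcal N=\bigwedge^rV\otimes\varepsilon$. It is self-dual, and its $\ell$-adic realization is constant.

By Lemmas 2.4 and 1.2(b), each weight component of $T\Psi_sV$ is a shifted object of $\mathcal A$. The components of opposite nonzero weights are dual to each other. Thus $N_s=T\Psi_s\mathcal N$ is a quadratic object of rank one. It is oriented if and only if the weight zero part of $T\Psi_sV$ is oriented.

**Proposition 2.5.** *The quadratic objects $N_0$ and $N_\infty$ are isometric in $\mathcal A$.*

*Proof.* Fix $\mathfrak m$, and put $H^j=R^j\Gamma\mathcal N$ and $H_c^j=R^j\Gamma_c\mathcal N$.

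We first show that $H_c^j\to H^j$ is zero for $j\ne1$. Pass to a finite cover of $\mathbb P^1$ that trivializes $\varepsilon$, and over which $\mathcal F$ becomes strictly semistable after blow-ups in the special fibers. This is possible at the quadratic singularities: after base change their equations are $Q(x)+z(z-t^e)=0$, and one blows up points. The $r$-fold fiber power then has a smooth projective model $\overline W$, again obtained by blow-ups in the special fibers [Ha].

Let $W\subset\overline W$ be the complement of the fibers above $S$ and of the $r$ ramification divisors $2ay+fw=0$. The $r$ pullbacks of $\xi$ and $A$ are trivial on $W$. Hence some polarization $L$ of $\overline W$ is trivial on $W$, and it kills the image of $Rh_c(W)$ in $Rh(\overline W)$. By hard Lefschetz this image vanishes in degrees below $\dim W=rd+1$.

The involution acts trivially on the ramification divisor. So $H^j_c\to H^j$ is a retract of $R^{rd+j}h_c(W)\to R^{rd+j}h(W)$. This proves the claim for $j\le0$. Duality gives it for $j\ge2$.

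Next, $R\Upsilon_s\mathcal N$ has Euler characteristic $1$ and is a summand of the line $R\Psi_s\mathcal N$, so the two are equal. The monodromy map on this line vanishes by weights. Hence $R\partial_s\mathcal N$ consists of one line in degree $0$ and one in degree $1$. The first line is $\omega_{\mathfrak m}N_s$.

Suppose that $H^0\to\bigoplus_s\omega_{\mathfrak m}N_s$ were zero. The long exact sequence would give $H^j=0$ for $j\neq1$, and duality would give $H^2_c=0$. Then $H^1$ would surject onto a space of dimension $|S|$. This contradicts $\chi(\Gamma\mathcal N)=2-|S|$.

Some $\sigma\in H^0$ therefore has a nonzero image $\sigma_s$. The square $(\sigma_s,\sigma_s)$ is the image of $(\sigma,\sigma)\in R^0h(U)$, so it does not depend on $s$. Thus $H^0\to\omega_{\mathfrak m}N_\infty$ is surjective, for every $\mathfrak m$.

The complex $T\Gamma\mathcal N$ lies in degrees $\le0$. By Lemma 1.2(a), the map $T\Gamma\mathcal N\to N_\infty$ has a section. Compose this section with the map to $N_0$. Both pairings are induced by the pairing into the weight zero part $\mathbf 1$ of $Th(U)$. The composite is therefore an isometry. ∎

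### 2.3. Proof of Theorem 2.1

We may assume that the varieties are connected. The cases $d=0$ and $n=1$ are clear.

(a) We use induction on $d$. Blowing up a point adds an oriented line to $H^d(Y)$, so we may assume that $\chi(Y)$ is even. The double covers are divisors of class $2\xi$, so their Euler characteristic is even. Hence $r$ is even. Choose $F_\infty$ by Lemma 2.2. By Proposition 2.5, the weight zero part $V_0$ of $T\Psi_0V$ is oriented.

Let $K$ and $K'$ be the kernels of the restrictions from $H^d(Y)$ and $H^d(Y')$ to $H^d(D)$. Let $G$ be $H^{d-2}(D)$ with the form $\int xyA$. Hard Lefschetz on $D$ gives
$$H^d(Y)=K\perp G,\qquad H^d(Y)\perp H^{d-2}(Z)\langle-1\rangle=H^d(Y')=K'\perp G\langle-1\rangle .$$
By induction and Remark 1.5(a), the object $K\perp K'$ is oriented.

The map $h_c(Y-D)\oplus h_c(Y'-D)\to\Psi_0\pi_*\mathbf 1$ comes from the smooth locus of $\pi$. It respects products and trace maps. In weight $d$ it gives an isometric embedding
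$$K\perp K'\to H^d(Y)\langle2\rangle\perp V_0.$$
The ranks agree by (2.1), so this is an isomorphism. Hence $H^d(Y)$ is oriented.

(b) Blow up a point, and use a large multiple of $L$ minus the exceptional divisor as the polarization. This scales the form and adds an oriented line. We may therefore assume that $b_{n-1}(X)$ is even.

Take $A$ to be a sufficiently divisible even multiple of $L$. Then $\chi(F)$ is even, so $\mathrm{Van}(F)$ has even rank. Choose $F$ by Lemma 2.2, and apply (a) and (1.1). ∎

## 3. Reciprocity

In Subsection 3.1 we realize prescribed elements of $E$ as ratios of discriminants. In Subsection 3.2 we combine this with class field theory.

### 3.1. Discriminants of blow-ups

**Lemma 3.1.** *Let $X$ have dimension $2m+1$, with $m\geq1$, and let $Z\subset X$ be smooth and connected of dimension $m$. Let $D$ be the exceptional divisor of the blow-up $\widetilde X$ along $Z$. For a polarization $L$ of $X$, put*
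$$\theta(L)=\int_Z\frac{c(N_{Z/X})}{1+L}-\int_X[Z]\cdot L^{-1}[Z].$$
*If $L-D$ and $L'-D$ are ample, then $\theta(L)$ and $\theta(L')$ are nonzero at every prime, and $\theta(L)/\theta(L')\in\mathbb Q^\times E^{\times2}$.*

*Proof.* We have
$$H^{2m}(\widetilde X)=H^{2m}(X)\oplus\bigoplus_{j=1}^m(-D)^jH^{2m-2j}(Z).$$
Put $v=c(N_{Z/X})/(1+L)$ and $u=v^{-1}$, with components $v_i$ and $u_i$ in codimension $i$. The form defined by $L-D$ satisfies
$$\bigl((-D)^i\gamma,(-D)^j\gamma'\bigr)=-\int_Z\gamma\gamma'u_{i+j-m}\qquad(i+j>0).$$

The block with $1\le i,j\le m-1$ is orthogonal to $H^{2m}(X)$. It is antitriangular, with Poincaré pairings on the antidiagonal. Its determinant is therefore a unit independent of $L$.

Replace $(-D)^m$ by $\zeta=\sum_{j=1}^m(-D)^jv_{m-j}$. Since $uv=1$, the vector $\zeta$ is orthogonal to that block. Moreover $(\zeta,\zeta)=\int_Zv_m$, and $(x,\zeta)=-\int_Zx$ for $x\in H^{2m}(X)$.

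The determinant for $L-D$ is thus a fixed unit, times the determinant for $L$, times $\theta(L)$. Apply Theorem 2.1(b) and Remark 1.5(b) to $X$ and to $\widetilde X$. ∎

**Proposition 3.2.** *Let $c_1,\dots,c_r\in\Sigma$, and let $\Omega\subset\mathbb R_{>0}^r$ be compact. There is $t_0$ with the following property. The elements*
$$t-\textstyle\sum_j\delta_jc_j,\qquad t\in\mathbb Q,\quad t\ge t_0,\quad \delta\in\Omega\cap\mathbb Q^r,$$
*are nonzero at every prime, and the ratio of any two lies in $\mathbb Q^\times E^{\times2}$.*

*Proof.* By Lemma 1.3 we may assume that $c_j=\|(\beta_j)_{(s_j)}\|^2$. Here $\beta_j\in H^{n+s_j}(X)$ is algebraic, $n$ is odd, and $s_j=2b_j+1\ge3$.

*The parameters $\delta_j$.* Let $C$ be an elliptic curve, and put $Y_j=(C\times C)^{b_j}$ and $X_1=X\times\prod_jY_j$. Write $\dim X_1=2m+1$. For $\lambda\in\mathbb Q_{>0}^r$, let $L_\lambda$ be the sum of $L$ and of the point classes of all elliptic factors, where the first factor of $Y_j$ is given the coefficient $\lambda_j$.

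Let $\vartheta\in H^1(C)\otimes H^1(C)$ be the middle Künneth component of the diagonal. Let $\gamma_j$ be the external product of $1$ on $Y_j$ and of $\vartheta^{\boxtimes b_i}$ on each $Y_i$ with $i\ne j$. It is a lowest weight vector of type $\mathrm{Sym}^{2b_j}$, and $\|\gamma_j\|^2$ is a fixed positive rational multiple of $\lambda_j$. Put
$$\beta=\sum_j\beta_j\boxtimes\gamma_j\in H^{2m+2}(X_1).$$

The terms of this sum generate mutually orthogonal representations. The components of $\beta_j$ have type $\mathrm{Sym}^s$ with $s\ge s_j$. Among these, only $s=s_j$ contributes to $\mathrm{Sym}^1$ in $\mathrm{Sym}^s\otimes\mathrm{Sym}^{2b_j}$. A highest weight vector tensored with a lowest weight vector generates the tensor product, so this contribution has a nonzero Clebsch–Gordan coefficient. Hence, for the polarization $L_\lambda$,
$$\|\beta_{(1)}\|^2=\sum_j\kappa_j\lambda_jc_j$$
with constants $\kappa_j\in\mathbb Q_{>0}$.

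*A smooth cycle.* Let $H$ be a very ample multiple of $L_{(1,\dots,1)}$. There is a smooth connected $Z\subset X_1$ of class $\nu\beta+\nu'H^{m+1}$, with $\nu,\nu'\in\mathbb Q$ and $\nu\ne0$. We recall Kleiman's construction [Kl].

A nonzero multiple of $\beta$ is the Chern character of a class $[\mathcal E]-\sum[\mathcal O(a_iH)]$, with $\mathcal E$ locally free of rank $e\ge m+2$. Twist $\mathcal E$ sufficiently. Then $c_{m+1}(\mathcal E)$ has the required form. It is the class of the locus $Z$ where $e-m$ general sections are dependent. The next degeneracy locus has codimension $2m+4$, so it is empty. Thus $Z$ is isomorphic to the zero locus of a general section of $\mathcal E\boxtimes\mathcal O(1)$ on $X_1\times\mathbb P^{e-m-1}$. It is smooth by Bertini's theorem. It is connected by the Lefschetz theorem for very ample bundles (compare [FL]).

The classes $L^i$ and the point classes generate a rational subrepresentation, for every $\lambda$. So the Lefschetz components of $H^{m+1}$ are algebraic. Put $\delta_j=\nu^2\kappa_j\lambda_j$. Then
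$$\|[Z]_{(1)}\|^2=\rho(\lambda)+\sum_j\delta_jc_j,$$
where $\rho(\lambda)$ is rational and is bounded for $\delta\in\Omega$.

*The parameter $t$.* Put $X_2=X_1\times\mathbb P^1\times\mathbb P^1$ and $Z_2=Z\times\mathbb P^1\times\{0\}$. Let $P_1$ and $P_2$ be the two point classes. Consider
$$\mathbf L=M(L_\lambda+P_1+\mu P_2),\qquad\mu\in\mathbb Q,\quad\mu\ge1.$$
For a fixed large integer $M$, all these classes with $\delta\in\Omega$ satisfy the ampleness hypothesis of Lemma 3.1 for $Z_2\subset X_2$.

The first term of $\theta(\mathbf L)$ is $(-1)^{m+1}\tau(\lambda)$, where
$$\tau(\lambda)=(m+1)M^{m+1}\int_ZL_\lambda^m+O(M^m).$$
The number $\tau(\lambda)$ is rational and independent of $\mu$. It is positive for large $M$.

To compute the second term, put $\eta_\pm=P_1\pm\mu P_2$, so that $P_2=(\eta_+-\eta_-)/2\mu$. Let $x=(L_\lambda^3)^{-1}L_\lambda[Z]$. The preimages of $[Z]\eta_-$ and $[Z]\eta_+$ under $L_\lambda+\eta_+$ are
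$$(L_\lambda^{-1}[Z])\eta_-\qquad\text{and}\qquad [Z]-L_\lambda^2x+L_\lambda x\,\eta_+-x\,\eta_+^2 .$$
Since $\int\eta_\pm^2=\pm2\mu$, we obtain
$$\int[Z_2]\cdot\mathbf L^{-1}[Z_2]=\frac{1}{2\mu M}\int[Z]\bigl(L_\lambda x-L_\lambda^{-1}[Z]\bigr)=\frac{(-1)^{m+1}}{2\mu M}\|[Z]_{(1)}\|^2 .$$
Therefore
$$(-1)^{m+1}2\mu M\,\theta(\mathbf L)=2\mu M\tau(\lambda)-\rho(\lambda)-\sum_j\delta_jc_j.$$
As $\mu$ varies, $2\mu M\tau(\lambda)-\rho(\lambda)$ takes every rational value above a bound that is uniform on $\Omega$. Lemma 3.1 completes the proof. ∎

### 3.2. The reciprocity argument

Call $x\in E$ *bounded* if $t\pm x\in\Sigma$ for some $t\in\mathbb Q$. Since $\Sigma$ is closed under sums and products, the bounded elements form a $\mathbb Q$-subalgebra $E_b$. If $t-x^2\in\Sigma$ for some $t\in\mathbb Q$, then $x$ is bounded, because $t+1\pm2x=(t-x^2)+(1\pm x)^2$.

**Lemma 3.3.** *Let $x_1,\dots,x_r\in E_b$. For all sufficiently small rational numbers $\epsilon_j$, we have $1+\sum\epsilon_jx_j\in\mathbb Q^\times E_b^{\times2}$.*

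*Proof.* Choose rational $a_j$ with $a_j\pm x_j\in\Sigma$. Apply Proposition 3.2 to these $2r$ elements, with coefficients $2\mp\epsilon_j'$, where $|\epsilon_j'|\le1$. Compare with $\epsilon'=0$ for one fixed large $t$. For small $u=\sum\epsilon_jx_j$ this gives $1+u=cs^2$, with $c\in\mathbb Q^\times$ and $s\in E^\times$.

For small $u$ we also have $1+u,\,1+2u\in\Sigma$. Then $(1+u)^{-1}$ and $2-(1+u)^{-1}$ lie in $\Sigma$. So $s^2$ and $s^{-2}$ are bounded, and hence $s\in E_b^\times$. ∎

**Proposition 3.4.** *We have $E=\mathbb Q$, embedded diagonally in $\mathbb A$.*

*Proof.* Consider the homomorphism
$$\chi\colon\mathbb A^\times\to\mathbb Z_2^\times/\{\pm1\}\simeq\mathbb Z_2,\qquad \chi(s)=s_2\prod_\ell|s_\ell|_\ell .$$
We write the target additively. The map $\chi$ kills $\mathbb Q^\times$. Let $F$ be the layer of degree $2^e$ in the cyclotomic $\mathbb Z_2$-extension of $\mathbb Q$. By class field theory, $\chi$ sends norms from $(F\otimes\mathbb A)^\times$ into $2^e\mathbb Z_2$.

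Let $s\in E_b^\times$. The field $F$ is totally real, so it is dense in $F\otimes\mathbb R=\mathbb R^{2^e}$. Choose $a,b\in F$ close to $(0,1,\dots,1)$ and $(1,0,\dots,0)$ respectively. The polynomial $\mathrm N_{F/\mathbb Q}(a+bT)\in\mathbb Q[T]$ is then as close to $T$ as we wish. Lemma 3.3, applied to $s^{-1},1,\dots,s^{2^e-1}$, gives
$$s^{-1}\,\mathrm N_{F/\mathbb Q}(a+bs)\in\mathbb Q^\times E_b^{\times2}.$$
In particular $a+bs$ is an idele. Thus $G=\chi(E_b^\times)$ satisfies $G\subseteq2G+2^e\mathbb Z_2$ for every $e$, and so $G=0$. In other words,
$$s_2=\pm\prod_\ell\ell^{\,v_\ell(s_\ell)}\qquad\text{for all } s\in E_b^\times. \tag{3.1}$$

Let $x\in E_b$. For small $\epsilon\neq 0$ the element $1+\epsilon x$ is a unit of $E_b$, so $x_2\in\mathbb Q$. Subtracting $x_2$, we may assume that $x_2=0$. For every prime $\ell$ and all large $N$, the unit $1+\ell^{-N}x$ has $2$-component $1$. By (3.1), its $\ell$-component is an $\ell$-adic unit. This forces $x_\ell=0$. Hence $E_b=\mathbb Q$.

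Now let $c\in\Sigma$, and let $t$ be large. By Proposition 3.2, the elements $(t\pm1-c)/(t-c)=1\pm(t-c)^{-1}$ lie in $\Sigma\cup-\Sigma$. If both lie in $\Sigma$, then $(t-c)^{-1}$ is bounded. Otherwise, for one choice of sign,
$$\tfrac14-\bigl(t\pm\tfrac12-c\bigr)^2=-(t\pm1-c)(t-c)\in\Sigma,$$
so $c$ is bounded. In both cases $c\in\mathbb Q$. Finally, $4x=(x+1)^2-(x-1)^2$ for every $x\in E$. ∎

## 4. Heights

In Subsection 4.1 we construct motivated Green operators on the weight spectral sequence. We prove Theorem 0.2 in Subsection 4.2 and Theorem 0.1 in Subsection 4.3.

### 4.1. Splitting the weight spectral sequence

Let $K$ be as in the introduction. Let $\mathcal X$ be a projective strictly semistable scheme of relative dimension $d$ over its ring of integers, with polarization $L$. Let $Y$ be the geometric special fiber. Let $Y^{(j)}$ be the disjoint union of the $(j+1)$-fold intersections of its components. After an unramified extension, Bertini's theorem gives a flag of strictly semistable hypersurface sections $\mathcal X\supset\mathcal X'\supset\cdots$. We assume that all their generic fibers satisfy the weight-monodromy conjecture.

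Spread out the strata, their polarizations and any finitely many cycles on them, and specialize to $\overline{\mathbb F}_p$. This preserves $\ell$-adic cohomology for all $\ell\ne p$. Fix one such $\ell$. A class or a map is now called *motivated* if it becomes the $\ell$-component of a motivated one. By Proposition 3.4, motivated endomorphisms have rational characteristic polynomials.

A motivated map $f$ is *split* if $fgf=f$ for some motivated $g$. Its kernel and image are then cut out by motivated projectors.

**Notation 4.1.** The first page of the weight spectral sequence [RZ], [Sa] is the complex $C$ with
$$C^i=\bigoplus_{r,s\ge0}H^{d-r-s+i}(Y^{(r+s)})(-s).$$
We give the summand $(r,s)$ the additional degree $\nu=s-r$.

The differential $\delta$ is a signed sum of restriction maps $\rho\colon(r,s)\to(r+1,s)$ and Gysin maps $\gamma\colon(r,s)\to(r,s-1)$. It lowers $\nu$ by $1$. The monodromy $N\colon(r,s)\to(r+1,s-1)$ is the identity if $s>0$ and zero otherwise. The operators $\delta$, $N$ and $L$ commute. With the usual signs [GN], each is self-adjoint up to sign for the Poincaré pairing between $C^i$ and $C^{-i}$. The spectral sequence degenerates at $H^*(C)$.

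Call a $\nu$-graded space with an operator $N$ *pure* if $N^\nu$ maps degree $\nu$ isomorphically onto degree $-\nu$ for all $\nu\ge0$. Such a space is an $\mathfrak{sl}_2$-module, whose raising operator we denote by $\Lambda$. Maps of pure spaces that preserve $\nu$ and commute with $N$ are $\mathfrak{sl}_2$-linear.

Each $C^i$ is pure, and its operator $\Lambda$ is motivated. Our assumption says that each $H^i(C)$ is pure. Hard Lefschetz on the generic fiber then shows that $L^i\colon H^{-i}(C)\to H^i(C)$ is bijective.

**Proposition 4.2.** *The differential $\delta$ is split. The operator $\Lambda$ on $H^*(C)$ and the inverses of the maps $L^i\colon H^{-i}(C)\to H^i(C)$ are motivated.*

*Proof.* We use induction on $d$, the case $d=0$ being clear. Let $C'$ be the complex attached to $\mathcal X'$.

*Step 1: degrees away from the middle.* Restriction $C^i\to C'^{\,i+1}$ is split injective for $i\le-1$, and bijective for $i\le-2$. Hence $\delta$ is split on $C^i$ for $i\le-2$, and $H^i(C)=H^{i+1}(C')$ in this range. By duality, $\delta$ is split on $C^i$ for $i\ge1$. In particular $L\delta=\delta L$ is split on $C^{-1}$.

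*Step 2: a Laplacian.* By (1.1), $C'^{\,0}$ is the orthogonal sum of $C^{-1}$ and of the vanishing cohomology of the strata. The Gysin map $C'^{\,1}\to C^2$ is injective. It follows that $H^0(C')$ is the orthogonal sum of this vanishing cohomology and of
$$M=\ker(L\delta\mid C^{-1})/\delta C^{-2}.$$
By induction, $M$ is pure. Its operator $\Lambda$ and the inverse of its form $(u,Lu')$ are motivated.

Let $P=\ker(L\mid C^0)$, and let $f\colon M\to P$ be induced by $\delta$. The kernel of $f$ is $H^{-1}(C)$, which is pure and nondegenerate. Its orthogonal complement
$$A=A(C)\simeq\ker(L\delta\mid C^{-1})/\ker(\delta\mid C^{-1})$$
is therefore pure. For the same reason $A(C')$ is pure.

Let $g\colon P\to M$ be the transpose of $f$. Its image is $A$, and $gf=0$. Both $f$ and $g$ commute with $N$ and lower $\nu$ by $1$. Put $f'=[\Lambda,f]$ and $g'=[\Lambda,g]$. Each of the pairs $(f,f')$ and $(g,g')$ transforms as a basis of the standard representation of $\mathfrak{sl}_2$. Define
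$$\Delta=gf'=g\Lambda f .$$
This motivated endomorphism of $M$ preserves $\nu$. It commutes with $N$, since $[N,\Delta]=\pm gf=0$. It kills $H^{-1}(C)$ and has image in $A$.

*Step 3: $\Delta$ is injective on $A$.* Let $S\subseteq\ker g$ be any $\mathfrak{sl}_2$-submodule of $P$. For $x\in S$, the element $\delta x$ is orthogonal to $\ker(L\delta\mid C^{-1})$. So $\delta x=L\delta y$ for some $y\in C^{-2}$. This $y$ is unique modulo $\ker\delta$, because $L$ is injective on $C^{-1}$. Moreover $L^2\delta y=\delta Lx=0$, so $y$ defines an element of $A(C')$.

The resulting map $S\to A(C')$ preserves $\nu$ and commutes with $N$. Its kernel $S\cap\ker\delta$ is therefore a submodule. This kernel maps to the pure space $H^0(C)$, so $S\cap\operatorname{im}\delta$ is a submodule too.

On the other hand, $S\cap\operatorname{im}\delta\subseteq P\cap\operatorname{im}\delta=fA$. Since $A$ is pure and $f$ is injective on it, $N^{\nu+1}$ is injective on the part of $fA$ of degree $\nu\ge0$. But $N^{\nu+1}$ kills the top degree $\nu$ of any nonzero pure space. Hence $S\cap fA=0$.

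Now let $A_1=\ker(\Delta\mid A)$. Then $S=fA_1+f'A_1$ is a submodule contained in $\ker g$. So $fA_1=0$, and $A_1=0$.

*Step 4: conclusion.* The characteristic polynomial of $\Delta$ is rational. Hence the projector onto $A$, and the inverse of $\Delta$ on $A$, are rational polynomials in $\Delta$. The map $\Delta^{-1}g\Lambda$ is thus a motivated left inverse of $f$ on $A$. Together with the splitting of $L\delta$, this splits $\delta$ on $C^{-1}$. By duality $\delta$ is split on $C^0$.

The space $H^{-1}(C)$ is a motivated orthogonal summand of $M$. With Step 1 and duality, this proves every assertion except the one about $\Lambda$ on $H^0(C)$.

We have a motivated decomposition $H^0(C)=LH^{-2}(C)\oplus\ker L$, and only the second summand remains. If $x$ is closed and $Lx=\delta Lu$, then $x-\delta u\in P$. Hence
$$\ker(L\mid H^0(C))=(P\cap\ker\delta)/fA.$$
Put $P_0=\ker g\cap\ker g'$. The relations $gf=g'f'=0$ and $gf'=-g'f=\Delta$ give a motivated decomposition $P=fA\oplus f'A\oplus P_0$. Since $P\cap\ker\delta\subseteq\ker g=fA\oplus P_0$, the quotient above is identified with $P_0\cap\ker\delta$. The identification is motivated in both directions. By Step 3, $P_0\cap\ker\delta$ is stable under the motivated operator $\Lambda$ of $C^0$. ∎

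### 4.2. Local heights

We recall the definition from [Be, §2.1]; see also [LL, Appendix B]. Let $z$ and $w$ be disjoint cycles of codimensions $a$ and $b$, with $a+b=d+1$. Suppose that their classes vanish in the cohomology of $X$ over $K^{\mathrm{ur}}$. Choose a class on the complement of $|z|$ with boundary $\mathrm{cl}(z)$. Restrict it to $w$, and take its trace in $H^1(K^{\mathrm{ur}},\mathbb Q_\ell(1))=\mathbb Q_\ell$. The result is $\langle z,w\rangle_\ell$.

This number is symmetric in $z$ and $w$. Pullback along an alteration multiplies it by a positive integer independent of $\ell$. On a regular model, let $\bar z$ and $\bar w$ be the closures, and let $v$ be a class supported on $Y$ such that $\mathrm{cl}(\bar z)-v$ vanishes in $H^{2a}(Y)$. With the usual sign convention,
$$\langle z,w\rangle_\ell=\bar z\cdot\bar w-v\cdot\bar w. \tag{4.1}$$
Here $\bar z\cdot\bar w$ is the ordinary intersection number.

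*Proof of Theorem 0.2.* After an alteration, $X$ has a model as in Subsection 4.1. Let $z_0$ and $w_0$ be the restrictions of $\bar z$ and $\bar w$ to $Y^{(0)}$. They are algebraic classes. Let
$$\iota\colon H^{*-2}(Y^{(0)})\to H^*(Y)\to H^*(Y^{(0)})$$
be the Gysin map into $\mathcal X$ followed by restriction. It is algebraic and self-adjoint. Since $Y$ is a principal divisor, $\iota=\pm\gamma\rho$.

Regard $z_0$ as an element of the summand $(0,0)$ of $C$. It is closed and represents the image of $\mathrm{cl}(z)$ in $H^*(C)$ [Sa, §2]. It is therefore exact. By Proposition 4.2, $z_0=\delta u$ with $u$ motivated of degree $\nu=1$.

Since $Nz_0=0$, the element $Nu$ is closed. On $H^*(C)$, the operator $N$ from degree $1$ to degree $-1$ has a motivated inverse. After changing $u$ by a closed motivated class, we may therefore write $Nu=\delta u'$ with $u'$ motivated. Comparing components gives
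$$z_0=\pm\gamma u_{0,1},\qquad u_{0,1}=\pm\rho u'_{0,0}\pm\gamma u'_{1,1}.$$
As $\gamma^2=0$, we get $z_0=\iota v$ for the motivated class $v=\pm u'_{0,0}$.

The class of $\bar z-v$ in $H^{2a}(Y)(a)$ lies in a Galois submodule that is pure of weight zero. It also lies in the kernel of restriction to $Y^{(0)}$, which has negative weights. So it vanishes. The same argument applies to $w$. Thus the local height is defined, and (4.1) gives
$$\langle z,w\rangle_\ell=\bar z\cdot\bar w-\int_{Y^{(0)}}v\,w_0. \tag{4.2}$$
This is rational by Proposition 3.4.

Let $\ell'$ be a second prime for which the cycles are homologically trivial. Choose a motivated $v'$ with $\iota v'=w_0$ in $\ell'$-adic cohomology. Lift $v$ and $v'$ to adelic motivated classes. Then
$$\int v\,w_0=\int v\cdot\iota v'=\int\iota v\cdot v'=\int z_0\,v'.$$
Indeed, all four numbers are rational by Proposition 3.4. So the first equality can be checked at $\ell'$, and the last at $\ell$. By (4.2) and symmetry, $\langle z,w\rangle_\ell=\langle z,w\rangle_{\ell'}$. ∎

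### 4.3. Global heights

*Proof of Theorem 0.1.* Represent the two classes by disjoint cycles $z$ and $w$. Let $D$ be a prime divisor of $B$. All the data, including $D$, descend to a finitely generated subfield of $k$, and this does not change the local height at $D$. Theorem 0.2 therefore gives a rational number $\langle z,w\rangle_D$ independent of $\ell$.

Let $j\colon U\to B$ be a dense open subscheme over which $X$ has a smooth projective model and the closures of $z$ and $w$ are disjoint. Then $\langle z,w\rangle_D=0$ whenever $D$ meets $U$. Define
$$h_\ell(z,w)=\sum_D\langle z,w\rangle_D\,[D]\in\mathrm{Pic}(B)\otimes\mathbb Q .$$

Suppose that $z$ is the boundary of a rational equivalence $\phi$. We may move $\phi$ to meet $w$ properly. The linking class is then the Kummer class of the value $\phi(w)\in k(B)^\times$, so the divisor above is principal. Hence $h_\ell$ is a well-defined bilinear pairing, and it is independent of $\ell$.

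It remains to compare $h_\ell$ with [RS]. Let $\mathcal V$ be the local system on $U$ with fiber $H^{2a-1}(X_{\overline{k(B)}},\mathbb Q_\ell(a))$. Removing a closed subset of codimension at least two does not change $H^2(B,\mathbb Q_\ell(1))$. We may therefore assume that $B-U$ is a smooth divisor and that the intermediate extension of $\mathcal V$ is $j_*\mathcal V$. The pairing of [RS] is then the cup product of the Abel–Jacobi classes in $H^1(B,j_*\mathcal V)$ and $H^1(B,j_*\mathcal V^\vee(1))$.

The class of $w$ gives an extension $0\to\mathbb Q_\ell(1)\to\mathcal G\to\mathcal V\to0$. It splits over the punctured strict henselization at each generic point of $B-U$. Away from codimension two it therefore stays exact under $j_*$. The cup product is the coboundary of the class of $z$ for this sequence.

After shrinking $U$, the cohomology of the pair $(X-|z|,|w|)$ provides a lift of the class of $z$ to $H^1(U,\mathcal G)$. The residue of this lift along $D$ lies in $H^2_D(B,\mathbb Q_\ell(1))=\mathbb Q_\ell$. By the definition in Subsection 4.2, it is $\langle z,w\rangle_D$. The localization sequences for $\mathbb Q_\ell(1)$, $j_*\mathcal G$ and $j_*\mathcal V$ now identify the coboundary with $\sum_D\langle z,w\rangle_D\,\mathrm{cl}(D)$. The universal sign is fixed by the case of good reduction, where both pairings are the intersection product. ∎

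**Corollary 4.3.** *Let $B$ be a smooth projective curve over $\overline{\mathbb F}_p$. The height pairing on $\mathrm{CH}^a_\ell(X)\times\mathrm{CH}^b_\ell(X)$ has bounded denominators. The quotients of these two groups by the kernels of the pairing are free abelian groups of the same finite rank.*

*Proof.* Local heights at places of good reduction are integers. At each of the finitely many other places, fix a semistable alteration. In (4.2), the class $v$ is obtained from $z_0$ by a motivated operator that does not depend on $z$. This operator is adelic, so a nonzero integer multiple of it preserves integral cohomology modulo torsion at every prime. The rational numbers (4.2) therefore have bounded denominators.

The pairing factors through finite-dimensional $\mathbb Q_\ell$-vector spaces, so its Gram matrices have bounded rank. Let $r$ be the maximal rank. Pairing with $r$ suitable cycles embeds either quotient in $(n^{-1}\mathbb Z)^r$, for some integer $n$, with image of rank $r$. ∎
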